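\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim*}{Claim}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}

\title{The polynomial threshold for locally Ramsey graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $m_n(k)$ be the least $m$ such that in some $n$-vertex graph every $m$ vertices contain both a clique and an independent set of size $k$. The problem of estimating this function goes back to Erd\H{o}s and Hajnal. We determine exactly when it is polynomial in $k$: this happens if and only if $\log k=\Omega(\sqrt{\log n})$. Above this threshold we show that $m_n(k)=k^{2+o(1)}$. Previously, a polynomial upper bound was known only for $k=n^{\Omega(1)}$. Equivalently, for fixed $C>2$, the number of vertices needed to force a set of $k^C$ vertices with no clique of size $k$ or with no independent set of size $k$ is $k^{\Theta(\log k)}$. The construction combines random labels with a tournament. The matching lower bound uses an entropy argument and a random tree of probability measures.
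\end{abstract}

\section{Introduction}

By the theorem of Erd\H{o}s and Szekeres \cite{ES}, every $n$-vertex graph has a clique or an independent set of size $\frac12\log n$. Erd\H{o}s \cite{E47} showed that the random graph has none larger than $2\log n$. A basic theme of Ramsey theory is to ask how much larger a set can be found once we demand less of it. One of the weakest demands is that the set should lack either large cliques or large independent sets.

This leads to a problem of Erd\H{o}s and Hajnal \cite{E91}. Following Alon, Buci\'c and Sudakov \cite{ABS}, call a graph \emph{$(m,k)$-locally Ramsey} if every set of $m$ vertices contains both a clique and an independent set of size $k$. Let $m_n(k)$ be the least $m$ for which such a graph on $n$ vertices exists. There is an immediate lower bound: if $n\ge 2k^2$, then
\begin{equation}\label{eq:trivial}
m_n(k)>k(k-1).
\end{equation}
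Indeed, otherwise we could pick $k-1$ disjoint independent sets of size $k$, and their union has no clique of size $k$.

The basic question is how close one can come to \eqref{eq:trivial}, and in particular whether $m$ can be polynomial in $k$. Erd\H{o}s asked whether $m=k^3$ is possible for $k=\log n$, and the authors of \cite{ABS} suspected that no fixed power of $k$ is possible there. Alon and Sudakov \cite{AS} obtained a lower bound of order $k^2\log n/\log\log n$ for polylogarithmic $k$; see \cite{BS} for more on the underlying Tur\'an-type problem. In the other direction, it is shown in \cite{ABS} that lexicographic powers of random graphs give $m_n(k)\le 2^{O(\sqrt{\log n\log k})}$. By alternating products with random perturbations, the same paper proves that $\log\log m_n(k)\le 6\sqrt{\log\log n\log\log k}$ for $k\ge\log n$. These upper bounds are polynomial in $k$ only when $k=n^{\Omega(1)}$.

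We determine the whole range of $k$ in which a polynomial bound holds. Our first result shows that \eqref{eq:trivial} is never off by more than a factor $2^{O(\sqrt{\log n})}$.

\begin{thm}\label{thm:upper}
For all $n,k\ge2$ we have $m_n(k)\le k^2\cdot 2^{O(\sqrt{\log n})}$.
\end{thm}

This is polynomial in $k$ as soon as $k\ge 2^{\Omega(\sqrt{\log n})}$. Our main result is a Ramsey theorem which says that no construction can be polynomial in a wider range.

\begin{thm}\label{thm:lower}
For every $C$ there is a $C'$ such that the following holds for all $k\ge2$. Every graph on at least $2^{C'\log^2k}$ vertices has a set of at least $k^C$ vertices which contains no clique of size $k$ or contains no independent set of size $k$.
\end{thm}

Together with \eqref{eq:trivial}, the two theorems give the following picture.

\begin{cor}
Let $n\to\infty$ and $2\le k=k(n)\le\sqrt{n/2}$. Then
\[
m_n(k)=\begin{cases}
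k^{\omega(1)}&\text{if }\log k=o(\sqrt{\log n}),\\
k^{\Theta(1)}&\text{if }\log k=\Theta(\sqrt{\log n}),\\
k^{2+o(1)}&\text{if }\log k=\omega(\sqrt{\log n}).
\end{cases}
\]
\end{cor}

The case $k=\log n$ lies far below the threshold, so Erd\H{o}s's question has a negative answer, as suspected in \cite{ABS}. That paper also introduced the \emph{local Ramsey number} $LR_m(K_k)$. It is the least $n$ such that every $2$-colouring of $K_n$ has $m$ vertices on which one of the colours has no $K_k$. We obtain its order of growth, which is neither polynomial nor exponential.

\begin{cor}
For every fixed $C>2$ and $m=\lceil k^C\rceil$ we have $LR_m(K_k)=k^{\Theta(\log k)}$.
\end{cor}

We prove Theorem~\ref{thm:upper} in Section~\ref{sec:tour}, and Theorem~\ref{thm:lower} in Sections~\ref{sec:sparse} and~\ref{sec:trees}.

\medskip\noindent\textbf{Notation.}
We write $K_k$ and $I_k$ for a clique and an independent set of size $k$, and $\omega(S)$ for the clique number of the subgraph induced by $S$. The symbol $\log$ refers to base $2$, and $a_+=\max(a,0)$.

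A \emph{measure} is a probability measure on the vertex set, and $\|\nu\|$ is its largest atom. Inequalities between measures are pointwise, and $\nu(f)=\sum_x\nu(x)f(x)$. We let $e_\nu(Y)$ be the probability that two independent samples from $\nu$ both lie in $Y$ and are adjacent.

Entropy $H$, mutual information $I$ and relative entropy $\KL$ use natural logarithms. Two laws are \emph{$\delta$-close} if their total variation distance is at most $\delta$. Besides the chain rule and the data processing inequality, we use three standard facts about laws $P,Q$. They are $\sqrt{\KL(P\|Q)}$-close (Pinsker). Every $f$ satisfies $\E_Pf\le\KL(P\|Q)+\ln\E_Qe^f$ (Donsker--Varadhan). Finally, the negative part of $\ln(P/Q)$ has $P$-expectation at most $1$.

\section{Locally Ramsey graphs and tournaments}\label{sec:tour}

Give each vertex a list of random labels, and call half of the coordinates red and half blue. We would like agreement in a red coordinate to force an edge, and agreement in a blue coordinate to force a non-edge. The pigeonhole principle would then find cliques and independent sets in every large set. The difficulty is that two vertices may agree in several coordinates. If conflicts are settled by a linear order on the coordinates, then all vertices with the same top label form a large homogeneous set. We settle them instead by a tournament in which every small set is beaten by a single element. Such tournaments were found by Erd\H{o}s \cite{E63}, answering a question of Sch\"utte.

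\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume that $n$ is large. Put
\[
\ell=\lceil\sqrt{\log n}\rceil,\qquad T=8^\ell,\qquad Q=kT^3,\qquad m=kTQ=k^22^{12\ell}.
\]
Colour half of $[T]$ red and half blue. Fix a tournament on $[T]$ such that for every set of at most $2\ell$ coordinates, and for each colour, some coordinate of that colour beats the entire set. A random tournament fails to have this property with probability at most $2T^{2\ell}(1-4^{-\ell})^{T/2-2\ell}<1$.

Give each vertex $x$ an independent uniform label $(x_1,\dots,x_T)\in[Q]^T$. Call $i$ the \emph{winner} of the pair $xy$ if $x_i=y_i$ and $i$ beats every other coordinate in which $x$ and $y$ agree. A pair has at most one winner. Join two vertices if they have a red winner.

Fix a colour and a set of $m$ vertices, and expose their labels one vertex at a time. For every coordinate $i$ of this colour and every $a\in[Q]$ we keep a bin $B_{i,a}$, initially empty. Its members have $i$-th label $a$, and any two of them have winner $i$. We stop if some bin reaches size $k$.

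Let $x$ be the next vertex. An \emph{obstruction} is a pair $(i,j)$ such that $i$ has our colour, $j$ beats $i$, and $x_j=y_j$ for some $y\in B_{i,x_i}$. Given the past, each pair is an obstruction with probability at most $k/Q$, and these events are independent for disjoint pairs. So the probability that there are $\ell$ disjoint obstructions is at most $(T^2k/Q)^\ell\le n^{-3}$. If there are not, take a maximal family of disjoint obstructions, and a coordinate $i$ of our colour which beats all the coordinates in it. An obstruction $(i,j)$ would be disjoint from the family, so there is none, and we put $x$ into $B_{i,x_i}$.

The bins hold fewer than $kTQ/2=m/2$ vertices unless one of them reaches size $k$. The probability that at least $m/2$ vertices are left out is at most $2^mn^{-3m/2}$. A union bound over the two colours and at most $n^m$ sets shows that, with positive probability, every $m$ vertices contain both $K_k$ and $I_k$.
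\end{proof}

\section{Robustly sparse measures}\label{sec:sparse}

We turn to Theorem~\ref{thm:lower}. We may take $C$ to be a positive integer. By Ramsey's theorem we may assume that $k$ is large. Put $\kappa=\log k$ and $m=k^C$. For this section and the next, fix an $n$-vertex graph in which every $m$ vertices contain $I_k$. Our goal is to find $m$ vertices with no $K_k$. Passing to an induced subgraph, we assume that $2^{\kappa^2}\le n\le2^{\kappa^3}$.

Let $p=12C+25$. Choose $0<\zeta\le1/p$ so that $\sum_{i\le\zeta d}\binom di\le2^{d/p}$ for all $d$. Then choose a sufficiently small constant $\eta>0$ with $\eta^\zeta\le2^{-p}$. Finally, set
\[
\tau=k^{-p-2-(C+2)\log(8/\eta)},\qquad B=k^{1/1000},\qquad K=B^{10}.
\]
All asymptotic notation refers to $k\to\infty$, and implied constants depend only on $C$.

The first step is to find sparse sets. We use the algorithm of Kleitman and Winston \cite{KW}.

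\begin{lem}\label{lem:pieces}
If $\|\mu\|\le m^{-3}$, then there are disjoint sets of total measure at least $1/2$, each of which satisfies $\mu(U)\ge m^{-4}$ and $e_\mu(U)\le k^{-1/2}\mu(U)^2$.
\end{lem}

\begin{proof}
It suffices to find one such set with $\mu(U)\ge m^{-3}$, assuming $\|\mu\|\le2m^{-3}$. We can then repeatedly condition on the uncovered vertices. Suppose that there is no such set.

Given an independent set $I$, start with $U$ equal to the whole vertex set. While $\mu(U)\ge m^{-3}$, take the first vertex $v\in U$ with $\mu(N(v)\cap U)\ge k^{-1/2}\mu(U)$ and delete it from $U$. If $v\in I$, also record $v$ and delete its neighbours. At most $3\sqrt k\ln m+1\le k/2$ vertices are recorded. They determine the final set $U$, which has measure below $m^{-3}$ and contains the rest of $I$. Hence $m$ independent samples from $\mu$ contain $I_k$ with probability at most $km^km^{-3k/2}=o(1)$. They are distinct with probability $1-o(1)$, a contradiction.
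\end{proof}

It is natural to iterate this lemma, passing to a sparse set and then building two independent sets with small clique number inside it. Section~\ref{sec:tour} shows what can go wrong. There may be a fixed set $Y$, such as the set of vertices with a given red label, whose intersections with all our sparse sets are dense. So we want a random measure $W$ which is typically sparse even after it is restricted to $Y$, for every fixed $Y$.

The next lemma provides this, up to an error term. A \emph{channel} $Z$ is a randomised map from vertices to a finite set of outputs. We write $\nu(Y\mid z)$ for the probability that $x\in Y$ given that $x\sim\nu$ produced the output $z$, and set it to $0$ if $z$ cannot occur. The \emph{capacity} of $Z$ is the supremum of $I(x;Z)$ over all laws of $x$.

\begin{lem}\label{lem:robust}
There is a constant $c_1$ such that the following holds whenever $\|\nu\|\le2^{-c_1\kappa^2}$. There are a random measure $W$ and a channel $Z$ of capacity $O(\kappa^2)$ such that $\E W\le24\nu$, always $W\le k^{O(1)}\nu$, and every set $Y$ with $\nu(Y)\ge\tau$ satisfies
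\begin{equation}\label{eq:robust}
\E\sqrt{e_W(Y)}\le\eta\,\nu(Y)+\eta^{-2}\,\E\big(\nu(Y\mid Z)-K\nu(Y)\big)_+ .
\end{equation}
On the right, $Z$ is applied to a sample from $\nu$.
\end{lem}

Here is the idea. By duality it is enough to handle a random set $Y$ with a given law. We sample $b=O(\kappa)$ short lists of such sets and concentrate $\nu$ on vertices which lie in members of many lists. Since the lists are short, a sparse set for this new measure stays sparse inside a typical member of a list. A sparse set carries only $O(\kappa)$ bits of information, so it cannot be tailored to most of the lists, and it must work for a fresh $Y$ as well. The lists are then discarded. This is why $W$ costs only a factor $k^{O(1)}$, although the lists cost $2^{O(\kappa^2)}$. The error term accounts for sets which depend on each other too strongly to be imposed simultaneously.

\begin{proof}
The admissible pairs $(W,Z)$ are closed under taking mixtures, where a mixture of channels also reports which channel was used. Both sides of \eqref{eq:robust} are linear under mixtures. By the minimax theorem it suffices, for each law $\pi$ on sets with $\nu(Y)\ge\tau$, to find an admissible pair with
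\begin{equation}\label{eq:goal}
\E_{Y\sim\pi}\E\frac{\sqrt{e_W(Y)}}{\nu(Y)}\le\frac\eta2+\eta^{-2}\beta+o(1),
\qquad\text{where}\quad
\beta=\E_{Y\sim\pi}\E\Big(\frac{\nu(Y\mid Z)}{\nu(Y)}-K\Big)_+ .
\end{equation}
We may assume that $\pi$ is supported on at most $n^4$ sets. Indeed, for a measure $\sigma$, the quantities $\sqrt{e_\sigma(Y)}/\nu(Y)$ and $(\sigma(Y)/\nu(Y)-K)_+$ lie in $[0,n]$ and change by $o(1)$ when $\sigma$ moves by $n^{-4}$ in total variation. By Hoeffding's inequality and a net of size $n^{O(n)}$, some $n^4$ samples from $\pi$ approximate both averages to within $o(1)$ for every $\sigma$.

\medskip\noindent\emph{Step 1: the channel.}
Let $V_0=\{x:\E_\pi[\one_Y(x)/\nu(Y)]\le8\}$, so that $\nu(V_0)\ge7/8$. Put $f_Y=\one_{Y\cap V_0}/(16\nu(Y))$. Let $b=\lceil b_0\kappa\rceil$, with the constant $b_0$ chosen later.

Sample $x\sim\nu$, and then sets $Y_1,\dots,Y_b$ as follows. Given the history $h=h_t=(Y_1,\dots,Y_{t-1})$, let $\nu_h$ be the conditional law of $x$. Call $Y$ \emph{blocked} at $h$ if $\nu_h(f_Y)>K$. Define
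\[
g_h(x,Y)=f_Y(x)\,\one[Y\text{ is not blocked at }h]+c_h(x),
\]
where $c_h(x)\in[1/2,1]$ is chosen so that $\E_\pi g_h(x,Y)=1$. Draw $Y_t$ with probabilities $\pi(Y)g_h(x,Y)$. Let $r_h(Y)=\nu_h(g_h(\cdot,Y))$. Then $1/2\le g_h\le1/\tau$ and $1/2\le r_h\le K+1$, and $\E_\pi r_h=1$. Bayes' rule gives
\begin{equation}\label{eq:bayes}
\nu_{h_{b+1}}(x)=\nu(x)\prod_{t=1}^b\frac{g_{h_t}(x,Y_t)}{r_{h_t}(Y_t)}\le(2/\tau)^b\nu(x).
\end{equation}
Call this the \emph{reference process}. The channel $Z$ outputs $h_t$ for a uniform $t\in[b]$. Given $x$, the probability of any history is at most $\tau^{-b}$ times its probability under the product of copies of $\pi$. So $Z$ has capacity at most $b\ln(1/\tau)=O(\kappa^2)$. Write $\beta_t$ for the value of $\beta$ with $t$ fixed, so that $\beta$ is the average of the $\beta_t$.

\medskip\noindent\emph{Step 2: the lists.}
Let $s=\lceil k^{1/4}\rceil$ and sample independent sets $Y_{t,i}\sim\pi$ for $t\in[b]$, $i\in[s]$. Given these lists, define a law $\mu$ on tuples $(i_1,\dots,i_b,x)$. For $t=1,\dots,b$, choose $i_t=i$ with probability proportional to $r_{h_t}(Y_{t,i})$, and put $Y_t=Y_{t,i_t}$. At the end choose $x\sim\nu_{h_{b+1}}$. There are only $\exp(\kappa^{O(1)})$ histories, so Hoeffding's inequality gives
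\begin{equation}\label{eq:norm}
\E\max_{t,h}\Big|\frac1s\sum_ir_h(Y_{t,i})-1\Big|\le2k^{-1/10}.
\end{equation}
The $t$-th list is independent of $h_t$. Therefore the law of $(Y_1,\dots,Y_b,x)$ under $\mu$, averaged over the lists, is $o(1)$-close to the reference process.

By \eqref{eq:bayes}, if $c_1$ is large then Lemma~\ref{lem:pieces} applies to the $x$-marginal of $\mu$. Choose one of the resulting sets with probability proportional to its measure, and let $\xi$ be $\mu$ conditioned on $x$ lying in it. Then $\xi\le m^4\mu$ and $\E[\xi\mid\text{lists}]\le2\mu$.

From now on $(i_1,\dots,i_b,x)$ is drawn from $\xi$. Let $\xi_{t,i}$ be the law of $x$ under $\xi$ given $i_t=i$, chosen arbitrarily if this event is null. For each $t$ draw a further vertex $x_t\sim\xi_{t,i_t}$ with fresh randomness, and put $D_t=(Y_t,x_t)$. If $q_i=\xi(i_t=i)$ and $e_i$ is the edge density of $\xi_{t,i}$, then $\sum_iq_i^2e_i\le k^{-1/2}$. By Cauchy--Schwarz,
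\begin{equation}\label{eq:nonadj}
\P(x\text{ is adjacent to }x_t)=\E\sum_iq_ie_i\le\sqrt{sk^{-1/2}}=o(1).
\end{equation}
For $t\le b$, let $d_t$ be the expected relative entropy of $\xi(i_t\mid i_1,\dots,i_{t-1})$ from $\mu(i_t\mid i_1,\dots,i_{t-1})$. Define $d_{b+1}$ in the same way for $x$ given all the indices. By the chain rule,
\begin{equation}\label{eq:dt}
d_1+\dots+d_{b+1}=\E\,\KL(\xi\|\mu)\le4\ln m.
\end{equation}

\medskip\noindent\emph{Step 3: forgetting the lists.}
We use the correlation rounding idea of \cite{Mon,RT}. A \emph{probe} chooses, for each $t$, a uniform index $i$, and reports $Y_{t,i}$ together with a sample from $\xi_{t,i}$. Given the lists and $\xi$, probes are independent of each other and of everything else.

We have $H(D_1,\dots,D_b)=\kappa^{O(1)}$. By the chain rule there is some $j\le k^{1/8}$ such that, given the sequence $\Pi$ of the first $j$ probes, the next probe has mutual information at most $k^{-1/8+o(1)}$ with $(D_1,\dots,D_b)$. Let $D_t^\circ=(Y_t^\circ,x_t^\circ)$ be the $t$-th entry of this next probe. Since the members of a list are independent,
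\[
I(Y_t^\circ;\Pi)\le\frac1s\sum_iI(Y_{t,i};\Pi)\le\frac{H(\Pi)}s\le k^{-1/8+o(1)}.
\]
Let $Q_t(\cdot\mid\Pi,Y)$ be the law of $x_t^\circ$ given $\Pi$ and $Y_t^\circ=Y$. Put $\F_t=(\Pi,D_1,\dots,D_{t-1})$. We compare three laws for a pair $(\F_t,(Y,x'))$, all with the same marginal on $\F_t$:
\begin{itemize}
\item $P_t$ is the law of $(\F_t,D_t)$.
\item $P_t'$ is defined in the same way, except that $i_t$ is drawn from $\mu(\cdot\mid i_1,\dots,i_{t-1})$.
\item Under $P_t^*$, given $\F_t$, the pair $(Y,x')$ has law $\pi(Y)r_{h_t}(Y)Q_t(x'\mid\Pi,Y)$.
\end{itemize}
By data processing, $\KL(P_t\|P_t')\le d_t$. Moreover, $P_t'$ and $P_t^*$ are $k^{-1/20}$-close. To see this, note that by the two information bounds above, $(\F_t,D_t^\circ)$ is $k^{-1/16+o(1)}$-close to the law in which $(Y,x')\sim\pi(Y)Q_t(x'\mid\Pi,Y)$ given $\F_t$. Multiply both laws by $r_{h_t}(Y)\le k^{1/100}+1$. The second becomes $P_t^*$. The first becomes $P_t'$, up to the normalising error bounded in \eqref{eq:norm}.

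\medskip\noindent\emph{Step 4: the entropy count.}
Let $\sigma_t$ be the conditional law of $x$ given $\F_t$. Our measure will be a trimmed version of $\sigma_1$, which depends only on $\Pi$. Put
\[
N_t(Y)=\sigma_t(g_{h_t}(\cdot,Y)),\qquad F_t(Y)=\frac{N_t(Y)}{r_{h_t}(Y)},\qquad
\Delta_t=\E\,\KL\Big(\sigma_{t+1}\,\Big\|\,\frac{\sigma_t\,g_{h_t}(\cdot,Y_t)}{N_t(Y_t)}\Big).
\]
Summing the logarithms and using \eqref{eq:bayes}, we get
\begin{equation}\label{eq:tele}
\E\,\KL(\sigma_1\|\nu)+\sum_{t=1}^b\Delta_t=\E\,\KL(\sigma_{b+1}\|\nu_{h_{b+1}})+\sum_{t=1}^b\E_{P_t}\ln F_t .
\end{equation}
By convexity, the first term on the right is at most $d_{b+1}$.

For the other terms, note that $F_t\le2/\tau$ and $\E_{P_t^*}F_t=1$. Fix a constant $0<\theta\le1/2$ with $(2/\tau)^\theta\le k^{1/40}$, and let $\gamma_t=\E_{P_t^*}(\sqrt{F_t}-1)^2$. Since $F^\theta\le1+2\theta(\sqrt F-1)=1+\theta(F-1)-\theta(\sqrt F-1)^2$, we have $\E_{P_t^*}F_t^\theta\le1-\theta\gamma_t$. The Donsker--Varadhan inequality now gives
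\[
\theta\,\E_{P_t}\ln F_t\le d_t+\ln\E_{P_t'}F_t^\theta\le d_t-\theta\gamma_t+k^{-1/40}.
\]
Together with \eqref{eq:dt} and \eqref{eq:tele}, this yields
\begin{equation}\label{eq:budget}
\E\,\KL(\sigma_1\|\nu)+\sum_{t=1}^b(\Delta_t+\gamma_t+d_t)=O(\kappa),
\end{equation}
with an implied constant which does not depend on $b_0$.

We modify the law of $(\F_t,D_t,x)$ in stages. First draw $x$ from $\sigma_tg_{h_t}(\cdot,Y_t)/N_t(Y_t)$ instead of $\sigma_{t+1}$. Then replace $P_t$ by $P_t'$, then by $P_t^*$, and finally by $F_tP_t^*$. The total change is at most
\[
\delta_t=\sqrt{\Delta_t}+\sqrt{d_t}+k^{-1/20}+\sqrt{\gamma_t}.
\]
The resulting law has a simple description.
\begin{quote}
$(*)$ The pair $(\F_t,x)$ has its original law. Then $Y_t$ is drawn with probabilities $\pi(Y)g_{h_t}(x,Y)$, and then $x_t\sim Q_t(\cdot\mid\Pi,Y_t)$.
\end{quote}
By \eqref{eq:budget}, choosing $b_0$ large makes the average $\delta$ of the $\delta_t$ smaller than any given constant.

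\medskip\noindent\emph{Step 5: conclusion.}
Fix $t$. For each value $u$ of $\Pi$ and each set $Y$, define
\[
\alpha_{u,Y}(v)=\P(\Pi=u,\,Y_t=Y,\,x=v),\qquad
\alpha'_{u,Y}(v)=\P(\Pi=u,\,x=v)\,\pi(Y)f_Y(v).
\]
For a non-negative vector $a$, write $|a|$ for the sum of its entries, and $e(a)$ for the sum of $a(v)a(v')$ over ordered adjacent pairs.

The triples $(\Pi,Y_t,x)$ and $(\Pi,Y_t,x_t)$ have the same law. In $(*)$, the vertices $x$ and $x_t$ are independent given $(\Pi,Y_t)$. So replacing $x_t$ by an independent copy of $x$ given $(\Pi,Y_t)$ changes the law of $(\Pi,Y_t,x,x_t)$ by at most $4\delta_t$. By \eqref{eq:nonadj} and Cauchy--Schwarz,
\[
\sum_{u,Y}\sqrt{e(\alpha_{u,Y})}\le\sqrt{4\delta_t+o(1)}.
\]
Also by $(*)$,
\[
\sum_{u,Y}|(\alpha'_{u,Y}-\alpha_{u,Y})_+|\le\delta_t+\E\sum_Y\pi(Y)f_Y(x)\one[Y\text{ is blocked at }h_t]\le\delta_t+2\beta_t+o(1).
\]
For the last inequality, Step 2 shows that the expectation is at most $o(1)$ plus twice its value in the reference process. That value is at most $\beta_t$, since a blocked set has $\nu_h(f_Y)\le(\nu_h(Y)/\nu(Y)-K)_+$. Now $e(a')\le e(a)+2|a'|\,|(a'-a)_+|$ for all non-negative $a,a'$. Applying Cauchy--Schwarz again and averaging over $t$, we obtain
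\begin{equation}\label{eq:untrimmed}
\E_{Y\sim\pi}\E\frac{\sqrt{e_{\sigma_1}(Y\cap V_0)}}{16\nu(Y)}=\sum_{u,Y}\sqrt{e(\alpha'_{u,Y})}\le4\sqrt{\delta+\beta}+o(1).
\end{equation}

It remains to trim $\sigma_1$. By Step 2, $\E\sigma_1\le2\bar\mu$ for a measure $\bar\mu$ which is $o(1)$-close to $\nu$. Delete the vertices outside $V_0$, those where $\E\sigma_1>4\nu$, and those where $\sigma_1>k^{c}\nu$. For a large constant $c$, the expected masses deleted are at most $1/4+o(1)$, $o(1)$ and $1/20$ respectively, the last by \eqref{eq:budget} and Markov's inequality. So with probability at least $1/3$, at least half of the mass remains. Condition on this event and normalise to obtain $W$. Then $\E W\le24\nu$ and $W\le2k^c\nu$. By \eqref{eq:untrimmed}, the left side of \eqref{eq:goal} is at most $384\sqrt{\delta+\beta}+o(1)$. This proves \eqref{eq:goal}, provided that $\eta$ is small and $\delta$ is small in terms of $\eta$.
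\end{proof}

\section{Clique-free sets and random trees}\label{sec:trees}

Let $d=\lfloor\log B/(p+10)\rfloor=\Theta(\kappa)$. Starting from $W_0=\nu$ and applying Lemma~\ref{lem:robust} repeatedly, we obtain a random \emph{chain} $W_0,W_1,\dots,W_d$. Let $Z_i$ be the channel which the lemma assigns to $W_i$. The chain is defined whenever $\|\nu\|\le2^{-c_2\kappa^2}$ for a suitable constant $c_2$, and it satisfies $\E W_d\le24^d\nu$ and $W_d\le2^{O(\kappa^2)}\nu$.

We first deal with the error term in \eqref{eq:robust}. Fix a set $Y$ and a number $\rho>0$. For $0\le i<d$, call a vertex $x\in Y$ \emph{marked at level $i$} if the output $z$ of $Z_i$ on $x$ satisfies $W_i(Y\mid z)\ge B^8\rho$ with probability at least $\eta^3$. Call $x$ \emph{bad} if it is marked at $\zeta d$ or more levels, and let $\mathrm{Bad}(Y,\rho)$ be the set of bad vertices.

Revealing the outputs of all the channels could cost $\kappa^3$ bits, which is too much. The next lemma shows that $O(\kappa^2)$ bits suffice to confine almost all bad vertices to the event that $Y$ has measure above $\rho$. We will choose $\rho$ so that this event is rare.

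\begin{lem}\label{lem:cover}
Fix a finite set of values of $\rho$. The chain can be extended by a random $X$, which is either a measure or $0$, such that $\P(X\ne0)\ge1/2$, $\E[X\mid W_0,\dots,W_d]\le W_d$ and $X\le2^{O(\kappa^2)}W_d$. Moreover, for each of these $\rho$ and each $Y$ with $\nu(Y)\ge\tau$,
\[
\E\big[X(\mathrm{Bad}(Y,\rho))\,\one[X(Y)\le\rho]\big]\le3\nu(Y)/B.
\]
\end{lem}

\begin{proof}
By the minimax theorem it suffices, given a law $\pi$ on pairs $y=(Y,\rho)$, to make the $\pi$-average of the left side divided by $\nu(Y)$ at most $2/B$.

Sample the chain and $x\sim W_d$, and generate $y_1,y_2,\dots$ as follows. Let $X_j$ be the law of $x$ given the chain and $y_1,\dots,y_{j-1}$. Call $y=(Y,\rho)$ \emph{active} if $x\in\mathrm{Bad}(Y,\rho)$ and $X_j(Y)\le B^2\rho$. Let $R_j(x)$ be the sum of $\pi(y)/\nu(Y)$ over active $y$. If $R_j(x)\le1/B$, then $y_j$ and all later terms are the symbol ``stop''. Otherwise $y_j$ is an active pair, chosen with probability $\pi(y)/(\nu(Y)R_j(x))$.

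\begin{claim*}
For some $N=O(\kappa)$, the process stops within $N$ steps with probability at least $3/4$.
\end{claim*}

\begin{proof}
Suppose that it survives $N$ steps with probability at least $1/4$. Choose a uniform level $i$, and let $z$ be an output of $Z_i$ on $x$, using fresh randomness. Fix $j\le N$. By the definition of a bad vertex, with probability at least $\zeta\eta^3/4$ the term $y_j$ is a pair $(Y,\rho)$ with $W_i(Y\mid z)\ge B^8\rho$. Whenever $y_j$ is a pair, we have
\[
\P(y_j\mid\text{chain},y_{<j})\le B\pi(y_j)X_j(Y)/\nu(Y)\le B^3\pi(y_j)\rho/\nu(Y).
\]
On the other hand, the probability that $y_j$ is a pair with
\[
\P(y_j\mid\text{chain},y_{<j},i,z)<B^{-1}\pi(y_j)W_i(Y\mid z)/\nu(Y)
\]
is at most $B^{-1}\sum_y\pi(y)\E W_i(Y\mid z)/\nu(Y)\le24^d/B=o(1)$. Here we used that the law of $x$ given $W_0,\dots,W_i$ is at most $24^{d-i}W_i$. So the ratio of the two conditional probabilities is at least $B^4$ with probability $\Omega(1)$. It follows that $I(y_j;(i,z)\mid\text{chain},y_{<j})=\Omega(\kappa)$. The sum of these quantities over $j$ is at most $I(x;(i,z)\mid\text{chain})=O(\kappa^2)$, by the capacity bound. Hence $N=O(\kappa)$.
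\end{proof}

If the first stop occurs at step $j\le N$, let $X=X_{j+1}$. Otherwise let $X=0$. Pairs with $X_j(Y)\le B^2\rho$ contribute at most $X(R_j)\le1/B$ to the average we wish to bound. For any other pair, $X(Y)\le\rho$ implies $X(Y)\le B^{-2}X_j(Y)$. So these pairs contribute at most $B^{-2}N24^d\le1/B$ in expectation.

Finally, given the chain and $x$, a stopped sequence has probability at most $(B/\tau)^Nq$, where $q=\pi(y_1)\cdots\pi(y_{j-1})$. The values $q$ sum to at most $N$. So the sequences whose probability given the chain is below $q/(4N)$ have total probability at most $1/4$, and we reset $X=0$ for them. For all other sequences, $X\le4N(B/\tau)^NW_d=2^{O(\kappa^2)}W_d$.
\end{proof}

We can now describe the induction. Say that a random set $S$ is \emph{$(\nu,\Lambda,\eps)$-thin} if
\[
\P\big(\omega(S\cap Y)\ge t\big)\le\Lambda t^{-p}\nu(Y)+\eps\qquad\text{for every set $Y$ and every real $t>0$.}
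\]
A single sample from $\nu$ is $(\nu,1,0)$-thin.

One \emph{round} of the construction uses the complete binary tree of depth $d$. The root holds $\nu$. Each internal node applies Lemma~\ref{lem:robust} to the measure it holds, draws one measure, and passes it to both children, which continue independently. The measures on a path from the root to a leaf form a chain. Each leaf extends its chain by an $X$ from Lemma~\ref{lem:cover}. If $X\ne0$, it then draws an $(X,\Lambda,\eps)$-thin set. The round outputs the union $S$ of these sets.

The point of the next lemma is that $\Lambda$ grows by only a fixed power of the number of leaves, and this power does not depend on $p$.

\begin{lem}\label{lem:round}
Let $1\le\Lambda\le k^p$. For a suitable set of values $\rho$ in Lemma~\ref{lem:cover}, the set $S$ is $(\nu,\Lambda',\eps')$-thin, where $\Lambda'=2^{12d}\Lambda$ and $\eps'=(8/\eta)^d(\eps+\Lambda\tau)$.
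\end{lem}

\begin{proof}
Fix $Y$ and $t$. We may assume that $t\in[n]$. If $\nu(Y)<\tau$, then $S$ meets $Y$ with probability at most $48^d\Lambda\tau+2^d\eps\le\eps'$. So assume that $\nu(Y)\ge\tau$.

Split a clique of size $t$ in $S\cap Y$ among the leaves, sort the parts by size, and group their ranks dyadically. This shows that for some $0\le u\le d$ the following event $\mathcal A_u$ holds: some clique in $Y$ has at least $t2^{-u}/(d+1)$ vertices from each of $2^u$ leaves. It is therefore enough to prove that
\begin{equation}\label{eq:Au}
\P(\mathcal A_u)\le2^{11d}\Lambda t^{-p}\nu(Y)+2(4/\eta)^d\eps .
\end{equation}
Fix $u$ and put
\[
t'=t2^{-u-2d/p},\qquad\lambda=\Lambda(t')^{-p}=2^{pu+2d}\Lambda t^{-p},\qquad\rho=B/\lambda,\qquad w_0=1/(\lambda B).
\]
As $t$ and $u$ vary, $\rho$ takes finitely many values, and these are the ones we use in Lemma~\ref{lem:cover}. Note that $w_0\ge\tau$ and $Kw_0=B^8\rho$. Marks will refer to this $Y$ and $\rho$.

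The probability that some leaf has a clique of size at least $t'$ in $Y$ is at most $48^d\lambda\nu(Y)+2^d\eps$. This proves \eqref{eq:Au} if $u\le3d/p$, so assume that $u>3d/p$.

A \emph{$0$-configuration} at a node $v$ is a clique of size at least $t'$ in the set of some leaf below $v$. For $j\ge1$, a leaf has no $j$-configuration, and a \emph{$j$-configuration} at an internal node $v$ is one of the following:
\begin{itemize}
\item a $j$-configuration at a child of $v$;
\item the union of two $(j-1)$-configurations, one at each child, which are complete to each other and contain no vertex marked at $v$. We call such a configuration \emph{crossing}.
\end{itemize}
Let $\phi(w)=w+\min(w,w_0)/\eta$. This function is increasing and concave, and $\phi(w)\le2w/\eta$.

\begin{claim*}
Let $v$ be a node of height $h$ holding the measure $W$, and let $Y'\subseteq Y$. Given the measures on the path to $v$, the probability that $Y'$ contains a $j$-configuration at $v$ is at most
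\[
2^{7h}\eta^j\lambda\,\phi(W(Y'))+(4/\eta)^h\eps.
\]
\end{claim*}

\begin{proof}
For $h=0$ this follows from thinness and $\E X\le W$. Let $h\ge1$, let $W^+$ be the measure drawn at $v$, and put $\lambda_1=2^{7(h-1)}\eta^{j-1}\lambda$ and $\eps_1=(4/\eta)^{h-1}\eps$. By induction and concavity, configurations at the children contribute at most
\begin{equation}\label{eq:child}
48\eta\lambda_1\phi(W(Y'))+2\eps_1 .
\end{equation}
This settles the case $j=0$, so let $j\ge1$.

Let $Y''$ be the set of vertices of $Y'$ not marked at $v$. Put $w=W(Y'')$, $w^+=W^+(Y'')$ and $e=e_{W^+}(Y'')$. We show that, given $W^+$, a crossing configuration exists with probability at most
\begin{equation}\label{eq:cross}
\lambda_1\sqrt e+2\eta\lambda_1w^++2\eps_1/\eta .
\end{equation}
This is trivial if $\lambda_1w^+\ge1/\eta$. Suppose next that $w^+\le w_0/\eta^3$. We have $\lambda_1w_0\le2^{7d}/B=o(1)$, and the two children are independent. So the probability is at most $(2\lambda_1w^+/\eta)^2+2\eps_1\le\eta\lambda_1w^++2\eps_1$.

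In the remaining case put $\eps_2=\eta^2\lambda_1w^++\eps_1$. By induction, any fixed $A\subseteq Y''$ contains a $(j-1)$-configuration at a given child with probability at most $\lambda_1W^+(A)+\eps_2$. Let $A$ be the set of $z\in Y''$ such that $Y''\cap N(z)$ contains a $(j-1)$-configuration at the left child. Averaging over $z$ gives $\E W^+(A)\le\lambda_1e+\eps_2w^+$. The right half of a crossing configuration lies in $A$, and $A$ is independent of the right subtree. So the probability is at most
\[
\lambda_1(\lambda_1e+\eps_2w^+)+\eps_2\le\lambda_1^2e+2\eps_2/\eta.
\]
Since $\min(1,\lambda_1^2e)\le\lambda_1\sqrt e$, this proves \eqref{eq:cross}.

Now average over $W^+$. If $w\le w_0$, then $\E\sqrt e\le\E w^+\le24w\le24\eta\phi(w)$. If $w>w_0$, then $Kw\ge B^8\rho$. As no vertex of $Y''$ is marked, the channel $Z$ at $v$ satisfies
\[
\E\big(W(Y''\mid Z)-Kw\big)_+\le\P_{x\sim W}\big(x\in Y'',\ W(Y\mid Z)\ge B^8\rho\big)\le\eta^3w.
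\]
Hence \eqref{eq:robust} gives $\E\sqrt e\le2\eta w$. In both cases the expectation of \eqref{eq:cross} is at most $72\eta\lambda_1\phi(w)+2\eps_1/\eta$. Adding \eqref{eq:child} proves the claim, because $48+72\le2^7$.
\end{proof}

Let $j=\lceil\zeta d\rceil$, so that $\eta^j\le2^{-pd}$. We show that $\mathcal A_u$ implies one of the following events.
\begin{enumerate}
\item[(i)] Some leaf has $X(Y)>\rho$. By Markov's inequality, this has probability at most $48^d\lambda\nu(Y)/B$.
\item[(ii)] Some leaf with $X(Y)\le\rho$ has a clique of at least $t'$ bad vertices. By thinness and Lemma~\ref{lem:cover}, this has probability at most $2^d(3\lambda\nu(Y)/B+\eps)$.
\item[(iii)] The set $Y$ contains a $j$-configuration at the root. By the claim, this has probability at most $(2/\eta)2^{7d-pd}\lambda\nu(Y)+(4/\eta)^d\eps$.
\end{enumerate}
Suppose that $\mathcal A_u$ holds, while (i) and (ii) fail. For a vertex which is not bad, there are at most $2^{d/p}$ possibilities for the set of levels at which it is marked. So each of the $2^u$ leaves has at least $t'$ vertices of the clique with a common set of marked levels. At least $2^{u-d/p}>2^{2d/p}$ of these leaves share the same set $L$, where $|L|<\zeta d$.

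Consider a set of leaves which spans no subdivided complete binary tree of height $j$ branching only at levels outside $L$. It has size at most $2^{|L|}\sum_{i<j}\binom di\le2^{2d/p}$. Indeed, the maximum size $a(h,j)$ of such a set below a node of height $h$ is at most $2a(h-1,j)$ at levels in $L$, and at most $a(h-1,j)+a(h-1,j-1)$ at other levels. Our leaves therefore span such a tree, which gives (iii).

Since $B\ge2^{(p+10)d}$ and $\lambda\le2^{(p+2)d}\Lambda t^{-p}$, the three bounds add up to at most the right side of \eqref{eq:Au}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $J$ be the least integer with $2^{dJ}\ge k^{C+1}$. Then $J=O(1)$ and $2^{dJ}\le k^{C+2}$. Start with the uniform measure and perform $J$ nested rounds. Each surviving leaf of the last round draws a single vertex from its measure. A round increases the largest atom by a factor $2^{O(\kappa^2)}$. So if $n\ge2^{C'\kappa^2}$ and $C'$ is large, the construction is well defined and every final measure has atoms at most $2^{-\kappa^2}$. In particular, the vertices drawn are distinct with probability $1-o(1)$.

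By Lemma~\ref{lem:round}, the resulting set $S$ is thin with
\[
\Lambda=2^{12dJ}\le k^{p-1}\qquad\text{and}\qquad\eps\le J(8/\eta)^{dJ}\Lambda\tau\le Jk^{-3}.
\]
Taking $Y$ to be the whole vertex set shows that $S$ contains $K_k$ with probability $o(1)$.

At most $2^{dJ}$ vertices are drawn, and their expected number is at least $2^{dJ-J}$. So with probability at least $2^{-J-1}$, we draw at least $2^{dJ-J-1}\ge k^C$ vertices. Some outcome is therefore a set of at least $k^C$ vertices with no $K_k$.
\end{proof}

\section{Concluding remarks}

We have shown that $m_n(k)$ is polynomial in $k$ exactly when $\log k=\Omega(\sqrt{\log n})$. Our results do not give the exponent at the threshold. If $\log k=a\sqrt{\log n}$ with $a$ fixed, they show that $\log m_n(k)/\log k$ is asymptotically at most $2+O(1/a)$, and that it tends to infinity as $a\to0$. It would be interesting to know whether it converges for each $a$, and whether the limit equals $2$ for some finite $a$.

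The multicolour version of the problem was raised in \cite{ABS}. For any fixed number $r\ge2$ of colours, the threshold is the same. In Section~\ref{sec:tour}, split the coordinates into $r$ nearly equal classes and give each pair the colour of its winner, if it has one. The same proof gives an $r$-colouring of $K_n$ in which every $k^22^{O_r(\sqrt{\log n})}$ vertices contain $K_k$ in every colour. Theorem~\ref{thm:lower}, applied to one colour class, gives the converse.

The graphs of Section~\ref{sec:tour} share with small lexicographic products the property that sets of roughly $k^2$ vertices contain both $K_k$ and $I_k$. Structures which are lexicographic only locally also appear in Hajebi's recent disproof of the multicolour Erd\H{o}s--Hajnal conjecture \cite{Haj}. It is natural to ask whether the method of Theorem~\ref{thm:lower} limits the size of those structures as well.

\end{document}
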